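# Local–global compatibility to finite order and Breuil's lattice conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Taylor–Wiles patching functor for $\mathrm{GL}_n$ over an unramified extension of $\mathbb Q_p$ is purely local to any prescribed finite order, once the residual representation is sufficiently generic. No semisimplicity is assumed. For definite unitary groups of any rank at minimal level, it follows that the $K_1$-invariants of a mod $p$ Hecke eigenspace, and any given number of further layers, depend only on the Galois representation at $p$. We also deduce Breuil's lattice conjecture for generic tame types in arbitrary regular Hodge–Tate weights, for coefficients of bounded ramification. The proof rests on a highest weight structure on the generic part of the Iwasawa algebra.

## 1. Introduction

The completed cohomology of a definite unitary group is expected to realize a $p$-adic local Langlands correspondence. The most basic part of this expectation is that a Hecke eigenspace depends only on the Galois representation at $p$. Beyond $\mathrm{GL}_2(\mathbb Q_p)$ this is a difficult problem; see [BHH+] for a recent discussion of $\mathrm{GL}_2$. For the action of a maximal compact subgroup, the results we know of concern a few initial pieces of the eigenspace in dimension at most three, and they rely on explicit computations. In this paper we treat every dimension and any finite number of pieces.

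### 1.1. Mod $p$ cohomology

Let $F/F^+$ be a CM extension in which the places above $p$ are split and absolutely unramified. Let $\bar r:G_F\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ be automorphic for a definite unitary group. We assume the hypotheses of §5.1: the Taylor–Wiles conditions hold, the level is hyperspecial outside $p$, and the extremal weights are modular. The last condition holds when $\bar r$ is potentially diagonalizably automorphic and generic above $p$ [LLLM3].

Fix a set of places above $p$. Let $\mathcal O_p$ be the product of their rings of integers, $f$ its rank over $\mathbb Z_p$, and $\bar\rho$ the restriction of $\bar r$ to these places. Put $K=\mathrm{GL}_n(\mathcal O_p)$, with first congruence subgroup $K_1$. Let $\pi(\bar r)$ be the Hecke eigenspace in mod $p$ cohomology with infinite level at these places.

**Theorem 1.1.1.** *For all $n,f,N$ there is an integer $m$ such that, if $\bar\rho$ is $m$-generic, the $K$-representation $\pi(\bar r)[\mathfrak m_{K_1}^N]$ depends only on $\bar\rho$.*

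This means that two global situations with isomorphic $\bar\rho$, possibly over different fields, give isomorphic representations. In particular the socle of $\pi(\bar r)$, with its multiplicities, and the $K_1$-invariants are local.

For $n=2$, the case $N=1$ is due to [HW, LMS, Le], and the next layer is studied in [BHHMS]. For $n=3$, $N=1$ and tame $\bar\rho$, it is the main theorem of Le–Le Hung–Morra [LLM]. They observe that already there the answer is a point in a continuous family of representations with the same discrete invariants.

### 1.2. Breuil's lattice conjecture

Let $r:G_F\to\mathrm{GL}_n(\mathcal O_E)$ be an automorphic lift of $\bar r$ of the same level away from the chosen places. Suppose that its restriction $\rho$ to these places is potentially crystalline, with Hodge–Tate weights $\lambda+\eta$ and tame type $\tau$. Integral completed cohomology then induces a lattice in $\sigma(\lambda,\tau)=V(\lambda)\otimes\sigma(\tau)$.

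**Theorem 1.2.1.** *For all $n,f,\lambda,e$ there is an integer $m$ with the following property. If $\bar\rho$ and $\tau$ are $m$-generic and $E$ has ramification index at most $e$, then the homothety class of this lattice depends only on $\rho$.*

Breuil's conjecture [Br] is the case $n=2$, $\lambda=0$, proved by Emerton–Gee–Savitt [EGS]. Le–Le Hung–Levin–Morra proved it for $n=3$, $\lambda=0$ [LLLM1, LLLM4], and Chan treated higher weights for $n=2$ [Ch]. Those results have explicit genericity conditions and no bound on $e$. Our $m$ is ineffective. Since it grows with $N$, we also do not obtain the locality of all of $\pi(\bar r)$ for a fixed $p$.

### 1.3. Patching functors

Both theorems follow from a local statement. Let $\mathfrak a\subset W(\overline{\mathbb F}_p)[\![K]\!]$ be generated by $p$ and the augmentation ideal of $K_1$. Let $\mathfrak m$ be the maximal ideal of the patched ring.

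**Theorem 1.3.1.** *For all $n,f,h,N$ there is an integer $m$ with the following property. Let $\bar\rho$ be $m$-generic, and let $M,M'$ be self-dual minimal patching functors for $\bar\rho$ in $h$ variables (Definition 4.1.1). Then $M/\mathfrak m^NM\cong M'/\mathfrak m^NM'$ as functors on the modules killed by $\mathfrak a^N$.*

The obstacle to the methods of [EGS, LLLM1] is that for $n\geq4$ types are not residually multiplicity free, and deformation rings need not be normal. We avoid both problems by letting the Hodge–Tate weights vary. There are three steps.

In §2 we show that, in a limit where the genericity tends to infinity, the Iwasawa algebra has a highest weight structure. Its Verma modules $\Delta_x$ are indexed by the affine Weyl group and interpolate the types $\sigma(\lambda,\tau)$. Jantzen's sum formula bounds their Shapovalov determinants from below.

In §3 we study the variety $X_x$ which will support $M(\Delta_x)$. It is a moduli space of connections with an invariant flag. Unlike its fibers, it is regular in codimension two along a certain Cartier divisor.

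In §4 we construct an isometry $M\cong M'$, one Verma module at a time. The obstruction at each step is a double cover of the completion of $X_x$. The previous steps split it along the boundary, and Grothendieck's connectedness theorem then splits it everywhere.

Several ideas come from earlier work. Deforming a highest weight category over its weight space is the method of [AJS]. The use of self-duality to determine a patched module is due to Manning [Ma]. Patching functors on the classical category $\mathcal O$ were studied in characteristic zero by Hellmann–Hernandez–Schraen [HHS], using the geometry of [BHS]. Our input from $p$-adic Hodge theory is the local model theory of [LLLM2]. Several types are compared inside one space of étale $\varphi$-modules, as in [Le, BHHMS, LLM].

### 1.4. Notation

Let $\mathbb F=\overline{\mathbb F}_p$, $\mathcal O=W(\mathbb F)$, $\mathcal J=\mathrm{Hom}(\mathcal O_p,\mathcal O)$ and $\Gamma=K/K_1$. Let $G=\mathrm{GL}_n^{\mathcal J}$, with diagonal torus $T$ and Lie algebra $\mathfrak g=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n$. Let $d$ be the number of positive roots, $Q^+$ the monoid they generate, and $\eta=(n-1,\dots,0)^{\mathcal J}$. We identify $\mathfrak t$ with its dual by the standard form, and write $D_\alpha=(D,\alpha)$.

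We follow [LLLM2] for the Weyl groups $W\subset W_a\subset\widetilde W$, the $p$-dot action, the lowest alcove $C_0$, the Frobenius permutation $\pi$, the Serre weights $F(\kappa)$, and the tame types $\tau(s,\mu)$, with $\sigma(\tau(s,\mu))=R_s(\mu)$. We call $\bar\rho$ *$m$-generic* if $\bar\rho^{\rm ss}$ restricts to inertia as $\bar\tau(s,a+\eta)$, with $a$ lying $m$-deep in $C_0$. The Frobenius twist $V^{[1]}$ is normalized so that $V^{[1]}|_\Gamma=V|_\Gamma$.

**Limits.** We prove Theorem 1.3.1 by contradiction. We therefore fix $n,f$, a sequence of data $(p,\mathcal O_p,a)$ in which the depth $m$ of $a$ tends to infinity, and a nonprincipal ultrafilter. The index is suppressed. *Bounded* means bounded along the sequence, and assertions about the sequence are meant for almost all its terms.

Suppose that $V$ is a sequence of filtered modules and that each $V/\mathrm{Fil}^k$ has bounded length. Its *limit* is the inverse limit over $k$ of the ultraproducts of the $V/\mathrm{Fil}^k$. The limit of $\mathcal O$ is $\mathbf O=\mathbf k[\![\varpi]\!]$, where $\varpi$ is the class of $p$ and $\mathbf k$ is algebraically closed of characteristic zero. The limit $b_0\in\mathfrak t(\mathbf O)$ of $a+\eta$ satisfies

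$$b_{0,\alpha}+k\in\mathbf O^\times\quad\text{for every root }\alpha\text{ and every }k\in\mathbb Z.\tag{1.4.1}$$

## 2. Verma modules for $K$

In this section we construct the Verma modules (Theorem 2.3.2) and estimate their Shapovalov determinants (Proposition 2.4.1). Only representation theory is used.

### 2.1. Serre weights and types

For $x\in\widetilde W$ put $x*\mu=\pi^{-1}(x)\cdot\mu$. Write $x=t_\omega x_1$, where $x_1$ takes $C_0$ to a $p$-restricted alcove, and set

$$\sigma(x)=F(x_1*(a+\omega)).$$

These weights are pairwise distinct as $x$ runs over a bounded set.

Fix a generic point $o$ with $0<o_\alpha<1$ for all $\alpha>0$, and a generic linear form $\ell$ which is positive on the positive roots. We order $W_a$ totally by the value of $\ell(x(o))$.

Let $\zeta(x,y)=[\widehat Z(x*a):\widehat L(y*a)]$ be the multiplicity in a baby Verma module for $G_1T$. It is independent of $a$, and of $p$ for large $p$ [AJS]. With $\mathcal P$ denoting Kostant's partition function, put

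$$\delta(x,y)=\sum_{\theta\in Q^+}\mathcal P(\theta)\,\zeta(t_{-\theta}x,y).$$

Then $\delta(x,x)=1$. By strong linkage, $\delta(x,y)\ne0$ only if $x(o)-y(o)$ lies in the cone of positive roots.

For $x=t_\nu w$ with $w\in W$, and $\lambda$ dominant, put

$$\tau_{x,\lambda}=\tau(w,a+\nu-\lambda),\qquad V_{x,\lambda}=\sigma(\lambda,\tau_{x,\lambda}).$$

We call $\lambda$ *large* if it is bounded but far from the walls, relative to the finitely many $y$ under consideration.

**Lemma 2.1.1.**

1. *Let $\mu$ be a bounded element of the root lattice and $a'=a-\mu$. Let $V$ be a $G$-module whose constituents are $L(u*a')$, with $u\in W_a$ bounded. Then $[V|_\Gamma:\sigma(y)]=[V|_{G_1T}:\widehat L(t_\mu y*a')]$.*
2. *Every constituent of $\overline V_{x,\lambda}$ is some $\sigma(y)$. Its multiplicity is at most $\delta(x,y)$, with equality if $y=x$ or $\lambda$ is large.*

*Proof.* For $V'$ of bounded weights, the translation principle gives $L(u_1*a')\otimes V'=\bigoplus L(u_1*(a'+\omega))$, summed over the weights $\omega$ of $V'$. With Steinberg's tensor product theorem this proves (1).

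Jantzen's formula [Ja81, 4.3] reads

$$[\overline R_s(\mu):F(\kappa)]=\sum_\omega[\widehat Z(\mu+(s\pi-p)\omega+(p-1)\eta):\widehat L(\kappa)].$$

So $\sigma(t_{\nu-\eta+w\omega}y_1)$ has multiplicity $\zeta(t_\eta,t_\omega y_1)$ in $\overline R_w(a+\nu)$. This equals $\zeta(t_\eta w,t_{w\omega}y_1)$, by the $W$-invariance of the Steinberg character. Thus $[\overline R_w(a+\nu):\sigma(y)]=\zeta(x,y)$. Finally, the Brauer character of $V(\lambda)\otimes R_w(\mu)$ is the sum of those of $R_w(\mu+\omega)$ over the weights $\omega$ of $V(\lambda)$. ∎

Let $*$ also denote the anti-involution of $\mathcal O[\![K]\!]$ induced by transposition. Each $\sigma(y)$ has a symmetric contravariant form, and $p$ is odd. We can therefore choose idempotents $e_y=e_y^*$ such that $\mathcal O[\![K]\!]e_y$ is a projective cover of $\sigma(y)$.

### 2.2. Comparison with the Frobenius kernel

The graded ring of $\mathbb F[\![K]\!]$ for the $\mathfrak a$-adic filtration is $\mathcal G=\mathrm{Sym}(\mathfrak g)\rtimes\Gamma$. Let $\mathcal G_{>x}$ be the ideal generated by the $e_u$ with $u>x$ bounded.

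**Proposition 2.2.1.** *In any bounded range of degrees there are surjections*

$$\mathrm{Hom}_{G_1T}\big(\widehat Q(y*a),\ \widehat Z(x*a)\otimes\mathrm{Sym}(\mathfrak n^-\oplus\mathfrak t)^{[1]}\big)\twoheadrightarrow e_y(\mathcal G/\mathcal G_{>x})e_x ,$$

*where $\widehat Q$ denotes a projective cover. For $y=x$ this is a ring homomorphism with source $\mathrm{Sym}(\mathfrak t)$, and for every $y$ it is $\mathrm{Sym}(\mathfrak t)$-linear.*

*Proof.* For $\kappa$ restricted, $\widehat Q(\kappa)$ extends to a $G$-module $Q(\kappa)$ [Ja, II.11.11]. If $\kappa$ is deep, $Q(\kappa)|_\Gamma$ is the projective cover of $F(\kappa)$; see [LLLM1, §4.2].

Choose a bounded, very antidominant $\mu$ in the root lattice, and put $a'=a-\mu$. Write $y=t_\omega y_1$, with $y_1$ in a fixed set of representatives modulo central translations. Let $V_y$ be the simple $G$-module of lowest weight $\mu_y=\mu+\omega$, and put $Q_y=Q(y_1*a')\otimes V_y^{[1]}$.

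Let $H$ be $\Gamma$ or $G_1T$. Let $P_y^H$ be the projective cover of $\sigma(y)$, respectively of $\widehat L(t_\mu y*a')$. In both cases $Q_y|_H$ is a direct sum of modules $P^H_{t_\theta y}$ with $\theta\in Q^+$, and $\theta=0$ occurs once. Taking the corresponding component defines

$$c_H:\mathrm{Hom}_G(Q_y,Q_u\otimes\mathrm{Sym}^k\mathfrak g^{[1]})\to\mathrm{Hom}_H(P^H_y,P^H_u\otimes\mathrm{Sym}^k\mathfrak g^{[1]}).$$

*We claim that $c_H$ is bijective.* Replace $Q(u_1*a')\otimes\mathrm{Sym}^k\mathfrak g^{[1]}$ by a variable $G$-module with the same possible constituents. Both sides become exact functors, because $G/G_1$-modules of bounded weight are semisimple. So we may take this module to be simple. Both sides then vanish unless it has the form $L(y_1*a')\otimes V^{[1]}$.

In that case the source is $\mathrm{Hom}_G(V_y,V_u\otimes V)$, and the target has the dimension of the weight space $V_{\mu_y-\mu_u}$. The dimensions agree for $\mu$ antidominant enough. For $H=G_1T$, the map takes the coefficient between lowest weight vectors, and is injective.

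For $H=\Gamma$, let $T_y$ be the translation functor from $a'$ to $a'+\mu_y$, regarded as a summand of $-\otimes V_y$. A nonzero $\phi:V_y\to V_u\otimes V$ induces a natural transformation $\phi_*:T_y\to T_u\otimes V$ on the block of $a'$ for $G_1$. We must show that $\phi_*$ is nonzero on every simple module $L$.

If $L$ lies in the highest restricted alcove, then $T_yL$ and $T_uL$ are Cartan components, and the assertion follows by evaluating on highest weight vectors. Now let $0\to L_2\to L\to L_1\to0$ be a nonsplit extension of distinct simple modules. Suppose that $\phi_*$ is nonzero on $L_1$ and zero on $L_2$. It then induces a nonzero map $T_yL_1\to T_uL\otimes V$. By adjunction, $L$ receives a nonzero map from a module all of whose constituents are $L_1$. This is impossible. The block is connected, so the claim follows.

A composite through $Q_u$ satisfies $c_H(\phi\phi')=c_H(\phi)c_H(\phi')$ up to maps which factor through modules $P^H_{t_\theta u}$ with $\theta\ne0$. Let $I_G$ and $I_H$ be the spaces of maps which factor through objects with labels $>x$. Then $c_H(I_G)\subset I_H$. The reverse inclusion follows from the claim by descending induction on the middle label, of which only finitely many occur. Hence $c_\Gamma c_{G_1T}^{-1}$ identifies the quotients by $I_H$, compatibly with composition through the label $x$.

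Finally, $\widehat Q(x*a)$ has a baby Verma flag consisting of $\widehat Z(x*a)$ and modules with larger labels. Also $\widehat Z(x*a)\otimes\mathfrak g_\alpha^{[1]}=\widehat Z(t_\alpha x*a)$. So the quotient for $G_1T$ is a quotient of the space in the statement. ∎

### 2.3. The structure theorem

Let $\mathcal E$ be the algebra with idempotents $e_y$, $y\in W_a$, in which $e_y\mathcal Ee_x$ is the limit of $e_y\mathcal O[\![K]\!]e_x$ for the $\mathfrak a$-adic filtration. Modules, duals and completions are always taken componentwise. A sequence of $K$-lattices in which each $\sigma(y)$ has bounded multiplicity has an $\mathcal E$-module as its limit.

Let $J_{>x}$ and $J_{\ge x}$ be the closed ideals generated by the $e_u$ with $u>x$, respectively $u\ge x$. Define

$$\Delta_x=(\mathcal E/J_{>x})e_x,\qquad S=e_x\Delta_x .$$

Let $\mathbf V_{x,\lambda}$ be the limit of the lattice in $V_{x,\lambda}$ generated by a vector in the line $e_xV_{x,\lambda}$. It is a quotient of $\Delta_x$.

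**Lemma 2.3.1.** *Let $L_0\subset V_{x,\lambda}$ be a tensor product of lattices in $V(\lambda)$ and $\sigma(\tau_{x,\lambda})$. The image of $\mathcal O[\![K]\!]$ contains $p^c\,\mathrm{End}(L_0)$ for a bounded $c$.*

*Proof.* The image contains $p\mathfrak g$, acting on the first factor. It therefore contains a bounded multiple of every endomorphism of that factor. Hence it contains a bounded multiple of $1\otimes k$ for every $k\in K$. The orthogonality relations for $\Gamma$ finish the proof, as $|\Gamma|$ has valuation $d$. ∎

**Theorem 2.3.2.**

1. *$S=\mathbf O[\![D]\!]$ is a power series ring in the $nf$ coordinates of an element $D\in\mathfrak t(S)$, and $e_y\Delta_x$ is free of rank $\delta(x,y)$ over $S$.*
2. *For large $\lambda$, the fiber of $e_y\Delta_x$ at $D=\varpi(\lambda+\eta)$ is $e_y\mathbf V_{x,\lambda}$.*
3. *The form $\langle u,u'\rangle=u^*u'$ on $e_y\Delta_x$ is symmetric and $S$-bilinear, and its determinant $\det_{x,y}$ is nonzero. Multiplication gives $\Delta_x\otimes_S\Delta_x^*\cong J_{\ge x}/J_{>x}$, where $\Delta_x^*=e_x(\mathcal E/J_{>x})$.*

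*Proof.* We first construct $D$. Let $\omega=(1,\dots,1,0,\dots,0)$ in one factor of $G$. The truncated logarithm makes $p\mathfrak g$ act on any $K$-module $V$ killed by a bounded power of $\mathfrak a$. So $\Omega=\sum pE_{ij}\otimes E_{ji}$ acts naturally on $e_{t_\omega x}(V\otimes V(\omega))$.

The module $\mathcal O[\![K]\!]e_{t_\omega x}\otimes V(\omega)^\vee$ is the sum of $\mathcal O[\![K]\!]e_x$ and projectives with larger labels. Hence $e_{t_\omega x}(V\otimes V(\omega))=e_xV$ if $V$ has no constituent with label $>x$. By Yoneda's lemma, $\Omega$ defines an element of $S$. For $V=V_{x,\lambda}$ this line lies in $V(\lambda+\omega)\otimes\sigma(\tau_{x,\lambda})$, where $\Omega$ acts by $p(\lambda,\omega)$. Adding $\varpi\eta$, we obtain $D\in\mathfrak t(S)$ which acts on $e_x\mathbf V_{x,\lambda}$ by $\varpi(\lambda+\eta)$.

By Proposition 2.2.1, $\mathrm{gr}(S/\varpi)$ is a quotient of $\mathrm{Sym}(\mathfrak t)$. So $S$ has $nf$ topological generators $s_i$ in its maximal ideal, and its Hilbert function is at most that of $\mathbf O[\![s]\!]$. The vector $\lambda+\eta$ is an affine function of $s(\lambda)/\varpi \bmod\varpi$, and these vectors are Zariski dense in $\mathbf k^{nf}$. Hence the coordinates of $D$ are also generators, and no nonzero power series vanishes at all the points $\varpi(\lambda+\eta)$. So $\mathbf O[\![D]\!]$ is a quotient of $S$. Comparing Hilbert functions, it equals $S$.

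By Proposition 2.2.1 again, $e_y\Delta_x$ has $\delta(x,y)$ generators over $S$. By Lemma 2.1.1 it has a quotient of that rank at a dense set of points. This proves (1) and (2).

Each $V_{x,\lambda}$ has a nondegenerate contravariant form. So $*$ fixes every point $\varpi(\lambda+\eta)$, and is the identity on $S$. The fiber of $\langle\,,\rangle$ at this point is the limit of the contravariant form, and is nondegenerate by Lemma 2.3.1. The multiplication map in (3) is surjective. It is injective because its composite with the action on $\Delta_x$ is injective. ∎

Let $\nabla_x\supset\Delta_x$ be the dual $S$-lattice for $\langle\,,\rangle$. Since $e_x\nabla_x=e_x\Delta_x$, the quotient $\nabla_x/\Delta_x$ is killed by $J_{\ge x}$.

### 2.4. The Shapovalov determinant

Fix any $b\in\mathfrak t(S)$ congruent to $b_0$ modulo the maximal ideal. The *lower neighbors* of $x$ are the elements $x'<x$ of the following two forms, where $\alpha>0$ and $k\in\mathbb Z$. To each we attach a *wall* $\psi_{x'}\in S$:

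$$x'=t_{-k\alpha}x,\quad\psi_{x'}=D_\alpha-\varpi k;\qquad\qquad x'=t_{k\alpha}s_\alpha x,\quad\psi_{x'}=D_\alpha-\varpi(b_\alpha+k).$$

We call them translations and reflections. By (1.4.1), the walls generate pairwise distinct prime ideals.

**Proposition 2.4.1.** *Given finitely many $y$ and finitely many lower neighbors of $x$, there is an $\mathbf O$-point $\kappa$ of $S$ at which each of the given walls has valuation one, and*

$$\mathrm{val}\,\kappa(\textstyle\det_{x,y})\ \ge\ \displaystyle\sum_{x'}\delta(x',y)$$

*for each given $y$. The sum runs over all lower neighbors of $x$.*

*Proof.* Choose a bounded $\mu$ in the root lattice with $\mu_\alpha$ very large for all $\alpha>0$, and put $a'=a-\mu$. Let $V\subset V'$ be the Weyl and dual Weyl lattices over $\mathcal O$ of highest weight $\xi=t_\mu x*a'$. By Lemma 2.1.1(1) and Weyl's character formula, all constituents of $\overline V|_\Gamma$ have labels $\le x$, and $\sigma(x)$ occurs once. So $S$ acts on the limit of $e_xV$ through a character $\kappa$.

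The line $e_{t_\omega x}(V\otimes V(\omega))$ lies in the summand of highest weight $t_\mu x*(a'+\omega)$. There $\Omega$ acts by $p(a',\omega)$ modulo $p^2$. Thus $\kappa(D)\equiv\varpi(b_0-\mu)$ modulo $\varpi^2$, and the given walls have valuation one.

Jantzen's sum formula [Ja, II.8.19] gives the class of $V'/V$ as

$$\sum_{\alpha>0}\ \sum_{0<jp<(\xi+\eta)_\alpha}\chi(s_{\alpha,jp}\cdot\xi).$$

Only values of $j$ near the two ends of the range contribute to the given $\sigma(y)$. For the other values, the dominant representative of the weight lies far below $\xi$. The upper end gives the reflections. The lower end gives the translations with a minus sign, since $s_\alpha s_{\alpha,j}=t_{-j\alpha}$. Hence

$$[V'/V:\sigma(y)]=\sum_{\rm refl.}\delta(x',y)-\sum_{\rm transl.}\delta(x',y).$$

This number is the valuation of the determinant of the contravariant form on $e_yV$. It vanishes for $y=x$. So, after scaling by a unit, the map from $\Delta_x\otimes_\kappa\mathbf O$ to the limit of $V$ preserves the forms.

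Proposition 2.2.1 gives a basis of $e_y\Delta_x$ in which the elements coming from $\mathrm{Sym}^k\mathfrak n^-$ lie in $\mathfrak a^k\Delta_x$. The sum of the integers $k$ over this basis is $\sum_{\rm transl.}\delta(x',y)$. Since $\mathfrak aV\subset pV$, the valuation of $\kappa(\det_{x,y})$ exceeds $[V'/V:\sigma(y)]$ by at least twice this sum. ∎

## 3. Connections with an invariant flag

In this section we work over $\mathbf O$, so all fields have characteristic zero. We define the varieties $X_x$, describe their boundaries, and prove the regularity statement needed in §4 (Proposition 3.3.1).

### 3.1. Cells

Let $S=\mathbf O[\![\beta]\!]$, with $\beta\in\mathfrak t$. Put $b=b_0+\varphi\beta$, where $\varphi$ is the permutation of $\mathcal J$ induced by the Frobenius of a Breuil–Kisin module. For $x=t_\nu w$ put

$$\dot x=w^{-1}v^\nu,\qquad D_x=\varpi(b+\nu)-w\beta=\varpi b+x(-\beta).$$

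In the last expression translations are scaled by $\varpi$. We identify $S$ with the ring of §2.3 by $D=D_x$.

Let $\mathcal I$ be the group of polynomial matrices in $G[v]$ which are upper triangular at $v=0$, and $\mathfrak i$ its Lie algebra. Let $\mathcal I^-\subset G[\![1/v]\!]$ consist of the elements which are lower triangular unipotent at $v=\infty$. The neutral component of the thick flag scheme $\mathcal I\backslash G(\!(1/v)\!)$ is covered by the open sets $\mathcal I^-\dot x$, $x\in W_a$. Put

$$\Theta_g=v\,\frac{dg}{dv}\,g^{-1}+g\,b\,g^{-1}.$$

Let $\mathcal Y$ be the closed subscheme over $S$ on which $(v+\varpi)\Theta_g$ lies in $\mathfrak i$ and has diagonal $\beta$ at $v=0$.

On the chart $U_x=\mathcal Y\cap\mathcal I^-\dot x$ we have $(v+\varpi)\Theta_g=vC+B$. Here $B$ is upper triangular with diagonal $\beta$, and $C$ is lower triangular with diagonal $w^{-1}(b+\nu)$. By (1.4.1), this differential equation has a unique solution $g\in\mathcal I^-\dot x$ for any such $B,C$. So $U_x\cong\mathbb A^{2d}_S$. Right multiplication by $T$ acts linearly on $U_x$, and each root occurs once as a weight.

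Let $X_x^\circ\cong\mathbb A^d_S$ be the subspace of $U_x$ where $wBw^{-1}$ and $wCw^{-1}$ are lower triangular. Let $X_x$ be its closure in $\mathcal Y$.

**Lemma 3.1.1.** *A field-valued point $g$ of $\mathcal Y$ lies in $X^\circ_x$ if and only if $g\in\mathcal I\dot xH$, where $H$ is lower triangular with diagonal $1+O(1/v)$. The diagonal is then $(1+\varpi/v)^{D_x/\varpi}$. The cells $X_x^\circ$ are disjoint.*

Here $(1+\varpi/v)^{D/\varpi}$ is a series in $1/v$ whose coefficients are polynomials in $\varpi$ and $D$. It equals $\exp(D/v)$ when $\varpi=0$.

*Proof.* On $X^\circ_x$ the solution $g$ is triangular, by uniqueness. Conversely, let $g=\dot xH$. Then $(v+\varpi)\Theta_H=(v+\varpi)b-D_x+u$, which determines the diagonal of $H$. Here $u\in\mathfrak n^-[v^{\pm1}]\cap\dot x^{-1}\mathfrak i\dot x$, so the entry of $u$ at $-\alpha$ is $v^{k_\alpha}$ times a polynomial, for a fixed $k_\alpha$.

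Multiplying $H$ on the left by $1+\chi E_{-\alpha}$ changes this entry by

$$(v+\varpi)(v\chi'+b_\alpha\chi)-D_{x,\alpha}\chi ,$$

and otherwise changes only entries of greater height. By (1.4.1) we can reduce every entry to a multiple of $v^{k_\alpha}$. Then $g\in X^\circ_x$. Disjointness follows from the Iwasawa decomposition at $v=0$. ∎

### 3.2. The boundary

For $\omega=(0,\dots,0,1,\dots,1)$ in one factor, let $e_\omega$ be the corresponding wedge of basis vectors. Put

$$P_\omega(g)=(1+\varpi/v)^{-(D_x,\omega)/\varpi}\,g\,e_\omega .$$

Give the monomial $v^ke_{\omega'}$ the depth $k+(o,\omega')$. On $X^\circ_x$ we have $P_\omega\in\mathcal I\dot xe_\omega$. Hence on each chart of $X_x$, the vector $P_\omega$ is a Laurent polynomial whose terms have depth at least $(x(o),\omega)$, the depth of $\dot xe_\omega$. Let $\mathfrak f$ be the product over $\omega$ of the coefficients of $\dot xe_\omega$. It is a regular function on the chart.

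We also use, in each factor of $G$, the regular functions

$$c_k=\varpi^{-1}\big(\mathrm{tr}(\varpi C-B)^k-\mathrm{tr}(-B)^k\big)$$

on $\mathcal Y$. On $X_x$ the eigenvalues of $\varpi C-B$ are the coordinates of $D_x$, so $c_k$ restricts to an element $c_k(x)\in S$. For a lower neighbor $x'$, a direct calculation in the factor containing $\alpha$ gives

$$c_2(x')-c_2(x)=-2k\,\psi_{x'}\quad\text{or}\quad-2(b_\alpha+k)\,\psi_{x'},\tag{3.2.1}$$

for a translation or a reflection respectively. In both cases this is a unit multiple of the wall.

A positive root $\alpha$ is *resonant* at $\mathfrak q\in\operatorname{Spec}S$ if $D_{x,\alpha}$ lies in $\varpi\mathbb Z$ or in $\varpi(b_\alpha+\mathbb Z)$ at $\mathfrak q$. The two cases exclude each other if $\varpi\notin\mathfrak q$.

**Lemma 3.2.1.** *Let $g\in X_x$ lie over $\mathfrak q$. Then $g\in X^\circ_y$, where $y=t_{-\theta}xr\le x$, $\theta\in Q^+$, and $r\in W_a$ fixes $-\beta$ at $\mathfrak q$. We have $\mathfrak f(g)=0$ if and only if $r\ne1$. Moreover:*

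1. *If $\varpi\notin\mathfrak q$, then $D_x-\varpi\theta\in WD_x$ at $\mathfrak q$.*
2. *If $\varpi\in\mathfrak q$, then $\theta=0$, and $yx^{-1}$ lies in the affine Weyl group of the resonant roots.*

*Proof.* The lines spanned by the $P_\omega(g)$ form a flag defined over the field of rational functions in $v$. By the Iwasawa decomposition and Lemma 3.1.1, $g=i\dot yH$ lies in some cell $X^\circ_y$. Then

$$P_\omega=(1+\varpi/v)^{(D_y-D_x,\omega)/\varpi}\,i\dot ye_\omega ,$$

and the scalar factor must be a Laurent polynomial. So $D_y=D_x-\varpi\theta$ with $\theta\in Q^+$, where we take $\theta=0$ if $\varpi\in\mathfrak q$. Thus $r=x^{-1}t_\theta y$ fixes $-\beta$.

The least depth occurring in $P_\omega$ is $(t_\theta y(o),\omega)$. This gives $y\le x$ and the assertion about $\mathfrak f$.

Both (1) and (2) follow from $c_k(x)=c_k(y)$ at $\mathfrak q$. For (2), note that $c_k(x)=k\sum_i(b+\nu)_iD_{x,i}^{k-1}$ when $\varpi=0$. So the translation parts of $x$ and $y$ have the same sum over each set of equal coordinates of $D_x$. ∎

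On a given chart the degrees of the $P_\omega$ are bounded, so $X_x$ meets finitely many cells. Its fibers over $S$ therefore have dimension at most $d$. In particular a point of codimension $c$ lies over a prime of height at most $c$.

Call a prime divisor of $X_x$ a *boundary divisor* if it does not meet $X_x^\circ$. We use the standard fact that an element of $W$ which moves a vector by an element of the root lattice is a product of reflections in roots integral on that vector. At primes of height one, Lemma 3.2.1 then gives the following.

**Corollary 3.2.2.** *Every boundary divisor of $X_x$ is the closure of $X^\circ_{x'}\cap\{\psi_{x'}=0\}$, for a lower neighbor $x'$. For every lower neighbor, this closure is all of $X_{x'}\cap\{\psi_{x'}=0\}$, and it lies in no $X_u$ with $u\ne x,x'$.*

### 3.3. Regularity

**Proposition 3.3.1.** *$X_x$ is regular at every point of codimension at most two at which $\mathfrak f$ vanishes.*

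*Proof.* Let $g$ be such a point. We use the notation of Lemma 3.2.1, so $r\ne1$.

*Case 1: $\varpi\in\mathfrak q$ or $\theta\neq0$.* Then $\mathfrak q$ has height two. Let $s$ be the number of resonant roots. We claim that the elements $c_k(y)-c_k(x)$ span a subspace of $\mathfrak q/\mathfrak q^2$ of dimension at least $s$ at $\mathfrak q$.

If $\varpi\in\mathfrak q$, then $\mathfrak q=(\varpi,D_{x,\alpha})$ and $s=1$. Here $y$ is a lower neighbor of $x$, and (3.2.1) proves the claim.

If $\theta\ne0$, then $\mathfrak q$ is the intersection of a translation wall $\psi$, for a root $\alpha$, and a reflection wall $\psi'$, for a root $\alpha'\neq\alpha$. By (1.4.1) no other root is resonant. So $s=2$, and $D_x$ is regular at $\mathfrak q$. The claim follows from the identity $D_y-s_\alpha D_x=\psi\alpha-\psi'\alpha'$.

The torus contracts $X^\circ_y$ to its origin. It therefore suffices to prove regularity at the origin of $U_y$ over $\mathfrak q$, where $X_x$ has local dimension $d+2$. The tangent space there is a sum of weight spaces. By the claim, its zero weight space has dimension at most $2-s$. At most $d$ root lines are tangent to $X_y^\circ$.

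Each remaining root line corresponds to a positive root $\gamma$ and a first order point

$$\dot y\,(1+\epsilon\chi E_\gamma)\,(1+\varpi/v)^{D_y/\varpi},\qquad (v+\varpi)(v\chi'-b_\gamma\chi)+D_{y,\gamma}\chi=v^k ,$$

where $\chi$ is a series in $1/v$ of degree $k-1$. Suppose that this line is tangent to $X_x$. Since the $P_\omega$ are Laurent polynomials, $\chi$ is rational, with no finite poles except $0$ and $-\varpi$.

If $\chi$ has a pole at $-\varpi\ne0$, its leading term there gives $D_{y,\gamma}\in\varpi\mathbb Z$. Otherwise $\chi$ is a Laurent polynomial, and its lowest term gives $D_{y,\gamma}\in\varpi(b_\gamma+\mathbb Z)$. In either case $\gamma$ is resonant. So the tangent space has dimension at most $(2-s)+d+s$, as required.

*Case 2: $\varpi\notin\mathfrak q$ and $\theta=0$.* We work over $S_{\mathfrak q}$, keep $b$ fixed, and allow $\beta$ to move.

Let $s$ be a simple reflection of $W_a$ which does not fix $-\beta$ at $\mathfrak q$. The residue at $v=0$ then has distinct eigenvalues on the rank two subquotient of the lattice chain attached to $s$. Exchanging its eigenlines identifies $\mathcal Y$ with its analogue for the parameter $-s(-\beta)$. This does not change the diagonal of $H$ in Lemma 3.1.1, so it carries $X^\circ_u$ to $X^\circ_{us}$. Elements of $\widetilde W$ of length zero act in the same way. We may therefore assume that the stabilizer of $-\beta$ at $\mathfrak q$ is the Weyl group $W_L$ of a standard Levi subgroup $L\subset G$. Its semisimple rank is at most two.

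Let $L^+\subset L$ be the upper triangular subgroup, with Lie algebra $\mathfrak l^+$. Let $x_0\in xW_L$ be the element for which the $L$-block of $C$ is diagonal on $X^\circ_{x_0}$. The off-diagonal entries of the $L$-block $B_L$ of $B$ are then among the coordinates of $X^\circ_{x_0}$.

Let $\mathcal I^-_L\subset\mathcal I^-$ consist of the elements with trivial $L$-block at $\infty$. Multiplication embeds $(L^+\backslash L)\times\mathcal I_L^-\dot x_0$ as an open subscheme of the flag scheme. By Lemma 3.1.1, for $u\in W_L$ the cell $X^\circ_{x_0u}$ consists of the pairs $(l,g')$ such that:

- $l\in L^+u^{-1}L^+$;
- $g'\in X^\circ_{x_0}$, with $\beta$ permuted by $u$;
- $lB_Ll^{-1}\in\mathfrak l^+$.

Write $x=x_0u$ and $y=x_0u'$. Near $g$, the scheme $X_x$ is thus obtained by a regular base change from the Steinberg variety

$$\mathrm{St}_u=\overline{\{(l,B_L)\in (L^+\backslash L^+u^{-1}L^+)\times\mathfrak l^+:\ lB_Ll^{-1}\in\mathfrak l^+\}}.$$

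The Schubert varieties of $L$ are smooth. By [BHS, Proposition 2.5.3], the tangent space of $\mathrm{St}_u$ at the origin of the cell of $u'$ has dimension at most

$$\dim\mathrm{St}_u+\mathrm{length}(u)-\mathrm{length}(u')-\operatorname{codim}\mathfrak t^{u^{-1}u'}.$$

In rank at most two this equals $\dim \mathrm{St}_u$, unless $W_L=S_3$, $u$ is the longest element and $u'=1$. Outside that case, scaling $B_L$ proves smoothness over the whole cell.

In the exceptional case $\mathfrak q$ has height two. So $g$ is the generic point of the fiber of $X^\circ_y$, and $B_L$ is a regular element of $\operatorname{Lie}L$. Over such elements $\mathrm{St}_u\to\mathfrak l^+$ is an isomorphism. ∎

## 4. Patching functors

We now state the axioms, place the Galois deformation rings inside the varieties of §3, and prove Theorem 1.3.1.

### 4.1. Axioms

Let $R$ be the framed deformation ring of $\bar\rho$ over $\mathcal O$. It is a power series ring, since $\bar\rho$ is generic. Put $R_\infty=R[\![y_1,\dots,y_h]\!]$. Let $R_\infty(\lambda,\tau)$ be its potentially crystalline quotient of weight $\lambda+\eta$ and type $\tau$. When nonzero, it has dimension $\mathfrak d+1$, independent of $(\lambda,\tau)$.

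For an $\mathcal O[\![K]\!]$-module $V$ of finite length, let $V^*=\mathrm{Hom}_{\mathcal O}(V,\mathcal O[1/p]/\mathcal O)$, with $K$ acting through transposition.

**Definition 4.1.1.** A *self-dual minimal patching functor* is a nonzero exact $\mathcal O$-linear functor $M$ from finite length $\mathcal O[\![K]\!]$-modules to finite $R_\infty$-modules with the following properties. We extend it to lattices by inverse limits.

1. Each nonzero $M(V)$ is Cohen–Macaulay of dimension $\mathfrak d$.
2. If $L$ is a lattice in $\sigma(\lambda,\tau)$, with $\tau$ tame and $1$-generic, then $M(L)$ is an $R_\infty(\lambda,\tau)$-module of generic rank at most one.
3. There is a natural isomorphism $M(V^*)\cong\mathrm{Ext}_{R_\infty}^{\dim R_\infty-\mathfrak d}(M(V),R_\infty)$.
4. A Serre weight with $M(\sigma)\ne0$ lies in $W^?(\bar\rho^{\rm ss})$.
5. If $\bar\rho$ comes from a Breuil–Kisin module of generic type $\tau$ whose shape is a translation by a $W$-conjugate of $\eta$, then $M$ is nonzero on lattices in $\sigma(\tau)$.

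For the rest of this section, fix $h$ and a sequence of triples $(\bar\rho,M,M')$ whose genericity tends to infinity. By [LLLM2, §2.6], $W^?(\bar\rho^{\rm ss})$ consists of weights $\sigma(y)$ with $y\in W_a$ bounded.

### 4.2. Deformation rings

Let $\mathbf R$ be the limit of $R_\infty$. Let $\mathbf R(x,\lambda)$ be the limit of $R_\infty(\lambda,\tau_{x,\lambda})$, modulo $\varpi$-torsion. Let $\overline{\mathbf R}$ be the image of $\mathbf R$ in $\prod_{x,\lambda}\mathbf R(x,\lambda)$.

**Proposition 4.2.1.** *After adding $nf$ variables to $R_\infty$, the following hold.*

1. *There are $z\in W_a$, a point $\bar g\in X^\circ_z(\mathbf k)$ over the closed point of $S$, and a surjection*
$$\mathbf R_0:=\widehat{\mathcal O}_{U_z,\bar g}[\![w_1,\dots,w_{\mathfrak d-d}]\!]\twoheadrightarrow\overline{\mathbf R}$$
*under which $\operatorname{Spec}\mathbf R(x,\lambda)$ maps to the fiber of $X_x$ at $D_x=\varpi(\lambda+\eta)$.*
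2. *$M$ is nonzero on lattices in $V_{z,0}$.*
3. *For a lattice $L\subset V_{x,\lambda}$, a bounded power of $p$ kills $\bigwedge^2_{R_\infty}M(L)$.*

*Proof.* *Step 1: one type.* We recall the following from [LLLM2, §§5.2–5.4, 7.1–7.2]. Let $x=t_\nu w$ and $\tau=\tau_{x,\lambda}$. Over $R_\infty(\lambda,\tau)$, the étale $\varphi$-module has Frobenius matrix

$$\Phi=\mathsf A\,w^{-1}v^{a+\nu-\lambda}=:g\,v^{a+\eta},$$

where $\mathsf A$ is a point of the Pappas–Zhu model for $\lambda+\eta$. A gauge basis puts $g$ in $T\mathcal I^-\dot z$, for any chart containing its reduction. That reduction is independent of the type, as a point of the flag variety modulo $T$.

Define $\mathbf a_\tau$ by $\mathbf a_\tau=w^{-1}(a+\nu-\lambda+p\,\varphi\mathbf a_\tau)$. Putting $\beta=p\,\mathbf a_\tau$ and $b=a+\eta+\varphi\beta$, we get

$$\Theta_g=v\mathsf A'\mathsf A^{-1}+\mathsf A\mathbf a_\tau\mathsf A^{-1},\qquad D_x=p(\lambda+\eta).$$

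By [LLLM2, Proposition 7.1.10], the condition $(v+p)\Theta_g\in\mathfrak i$ holds modulo $p^{m-O(1)}$. In the limit it holds exactly.

After inverting $\varpi$, this condition cuts out a disjoint union of partial flag varieties, one for each dominant $\lambda'\le\lambda+\eta$. They are translates, under $T[\![v+\varpi]\!]$, of the $G$-orbits of the points $(v+\varpi)^{\lambda'}$ [LLLM2, §§3.3, 4.1].

We determine $\lambda'$ from the residue. The matrix $\Theta^\infty$ of Kisin's monodromy operator has a simple pole at $-p$, and satisfies

$$\Theta^\infty=v\Phi'\Phi^{-1}+p\,\Phi\,\varphi(\Theta^\infty)\,\Phi^{-1}.$$

As $\varphi(\Theta^\infty)$ is regular at $-p$, the residue of $\Theta^\infty dv/v$ has eigenvalues $\lambda+\eta$. The estimate which proves Proposition 7.1.10 of *loc. cit.* shows that the expansions of $\Theta^\infty$ and $\Theta_g$ at $-p$ agree modulo $p^{m-O(1)}$ to any bounded order. So only $\lambda'=\lambda+\eta$ occurs on $\mathbf R(x,\lambda)$.

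On the open cell of this flag variety, $\mathsf A\in\mathcal Iw^{-1}Hw$, with $H$ lower triangular with diagonal $(v+\varpi)^{\lambda+\eta}$. These points lie in $X^\circ_x$ by Lemma 3.1.1. Hence $g$ is an $\mathbf R(x,\lambda)$-point of $X_x$.

*Step 2: the point $\bar g$.* Since $M\ne0$, some $R_\infty(0,\tau_{y,0})$ with $y$ bounded is nonzero. The reduction of its matrix $g$ is a Laurent polynomial, so it lies in a cell $X^\circ_z$. Changing basis, we may take $\bar g\in T\dot zH$, with $H$ unipotent and in the normal form of Lemma 3.1.1.

Solving the differential equation at $\varpi=\beta=0$ shows that the entries of $H$ of height $j$ lie in $v^{-j}\dot z^{-1}\mathfrak i\dot z$. So $v^{-\eta}Hv^\eta\in\dot z^{-1}\mathcal I\dot z$. For the type $\tau_{z,0}$, the matrix $\mathsf A=\bar gv^\eta\dot z^{-1}$ therefore lies in $\mathcal I\,\dot zv^\eta\dot z^{-1}\,\mathcal I$. Axiom (5) gives (2).

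*Step 3: all types at once.* Write the deformations of the étale $\varphi$-module as $(1+\Xi)\,\bar gv^{a+\eta}$. To first order, a change of basis acts by

$$\partial(u)=u-\mathrm{Ad}(\bar gv^{a+\eta})\varphi(u).$$

Decompose $\mathfrak g(\!(v)\!)=\mathfrak g^+\oplus\mathfrak t\oplus\mathfrak g^-$. Here $\mathfrak g^+$ consists of the power series which are strictly upper triangular at $0$, and $\mathfrak g^-$ of the polynomials in $1/v$ which are strictly lower triangular at $\infty$.

Since $a$ is $m$-deep, $\partial$ is bijective on $\mathfrak g^+$. It sends each nonzero element of $\mathfrak g^-$ to one with a pole of order at least $m-O(1)$. So $\partial(\mathfrak g^+\oplus\mathfrak g^-)$ has a complement $\mathcal W\subset\mathfrak t\oplus\mathfrak g^-$ which is spanned by monomials and contains all those of pole order less than $m/2$.

By successive approximation, every deformation has a basis in which $\Xi$ has coefficients in $\mathcal W$. This basis is unique up to the formal torus. We add $nf$ variables to $R_\infty$ to parametrize it. Modulo a bounded power of $p$, the gauge bases of Step 1 for the chart $z$ are of this form, because their poles have bounded order. So the matrices $g$ of Step 1 all come from a single matrix over $\overline{\mathbf R}$.

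Likewise $\beta$ is defined over $\overline{\mathbf R}$. It is the diagonal of the constant term of $(v+\varpi)\Theta_g$, with $b=b_0+\varphi\beta$. Since $\bar g$ is triangular up to permutation, this equation for $\beta$ is a contraction, and has a unique solution.

For generic $\bar\rho$, passing to étale $\varphi$-modules is fully faithful on deformations [LLLM2, §7.2]. So $R_\infty$ is generated by the framing and patching variables together with boundedly many coefficients of $\Xi$. Coefficients of unbounded pole order vanish in $\overline{\mathbf R}$. The others are functions on $T\times U_z$. This proves (1).

*Step 4.* The equations of Step 1 belong to a fixed family of finite type over $\mathbb Z[p,\mathbf a]$, with $p$ regarded as a variable. After inverting $p$ and a fixed integer, this family is smooth, of relative dimension at most $d$. Hence the $\mathfrak d$-th Fitting ideal of the differentials of $R_\infty(\lambda,\tau)$ contains $p^c$, with $c$ bounded.

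This ideal is the sum of the Kähler differents over the Noether normalizations. Each of them lies in the corresponding Noether different. Since $M(L)$ is free over every Noether normalization, multiplication by $p^c$ on $M(L)$ factors through a free $R_\infty(\lambda,\tau)$-module. So $p^{2c}$ kills the torsion module $\bigwedge^2M(L)$. ∎

### 4.3. Patched Verma modules

Choose a general linear map $\Lambda=\mathcal O[\![x_1,\dots,x_{\mathfrak d}]\!]\to R_\infty$, the same for $M$ and $M'$. Each $M(\sigma)$ is free over $\Lambda/p$. Its rank is at most the multiplicity of some $R_\infty(0,\tau_{y,0})/p$. This multiplicity is bounded, since the special fiber of the family in Step 4 has dimension $d$.

Thus $M$ is given by tensoring with a projective right $\Lambda[\![K]\!]$-module with boundedly many indecomposable summands. Its limit

$$\mathbf M\cong\bigoplus_{y\in\mathcal S}e_y\mathcal E\,\widehat\otimes\,\mathbf\Lambda$$

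carries a commuting action of $\mathbf R$. Here $\mathcal S$ is a finite multiset, and $\mathbf\Lambda$ is the limit of $\Lambda$. By axiom (3) and duality over $\Lambda$, there is a perfect $*$-sesquilinear form $\mathbf M\times\mathbf M\to\mathcal E\widehat\otimes\mathbf\Lambda$ for which $\mathbf R$ is self-adjoint.

Put $\mathbf M_{\le x}=\mathbf M/\mathbf MJ_{>x}$ and $\mathbf M_{<x}=\mathbf M/\mathbf MJ_{\ge x}$. Put also

$$\mathcal N_x^\circ=\mathbf M\otimes_{\mathcal E}\Delta_x\ \subset\ \mathcal N_x=\mathbf M\otimes_{\mathcal E}\nabla_x .$$

Both are free over $A=S\widehat\otimes\mathbf\Lambda$, of rank $\sum_{y\in\mathcal S}\delta(x,y)$. By Theorem 2.3.2(3), the square

$$\begin{array}{ccc}\mathbf M_{\le x}&\longrightarrow&\mathrm{Hom}_S(\nabla_x,\mathcal N_x)\\ \downarrow&&\downarrow\\ \mathbf M_{<x}&\longrightarrow&\mathrm{Hom}_S(\nabla_x,\mathcal N_x/\mathcal N^\circ_x)\end{array}\tag{4.3.1}$$

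is cartesian. Indeed, both vertical maps are onto, with kernel $\mathcal N^\circ_x\otimes_S\Delta_x^*$.

The elements $x$ with $\mathcal N_x\neq0$ lie in finitely many translates of the positive cone, so they form an increasing sequence. Modulo any power of $\mathfrak a$, only finitely many idempotents act nontrivially on $\mathbf M$. Hence $\mathbf M_{\le x}$ changes only along this sequence, and $\mathbf M=\varprojlim\mathbf M_{\le x}$.

Let $\mathcal O_x$ be the quotient of $\mathbf R_0$ defined by $X_x$. If nonzero, it is reduced and equidimensional, of the same dimension as $A$. By excellence, the results of §3 apply to it.

The ring $\mathcal O_z$ is regular, with no boundary divisor. If $x\ne z$ and $\mathcal O_x\neq 0$, then $\mathfrak f$ lies in the maximal ideal. So every irreducible component contains a boundary divisor, and every boundary divisor contains a point of codimension two at which $\mathfrak f$ vanishes. By Proposition 3.3.1, $\mathcal O_x$ is regular in codimension one.

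**Proposition 4.3.1.** *$\mathcal N_x$ is an $\mathcal O_x$-module of rank one on every irreducible component. The quotient $\mathcal N_x/\mathcal N^\circ_x$ has length one at each boundary divisor, and length zero at every other prime divisor.*

*Proof.* For large $\lambda$, the fiber of $\mathcal N_x^\circ$ at $D=\varpi(\lambda+\eta)$ is the limit of $M(L)$, for a lattice $L\subset V_{x,\lambda}$. These points are dense. By Proposition 4.2.1(1), $\mathcal N^\circ_x$ and $\mathcal N_x$ are therefore modules over $\overline{\mathbf R}$ and over $\mathcal O_x$, and the two actions of $S$ on them agree. By (4.3.1), $\mathbf M$ is an $\overline{\mathbf R}$-module.

Each component of the support of $\mathcal N^\circ_x$ is finite and surjective over $\operatorname{Spec}A$. It thus meets these fibers away from $\varpi=0$. By Proposition 4.2.1(3), the rank on it is at most one.

We now argue by induction on $x$. This is legitimate because $\mathcal O_x\ne0$ forces $x(o)-z(o)$ to lie in the positive cone. The case $x=z$ follows from Proposition 4.2.1(2).

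The module $\mathcal N_x/\mathcal N^\circ_x=\mathbf M_{<x}\otimes(\nabla_x/\Delta_x)$ is killed by the product of the ideals of the $X_u$ with $u<x$. These $X_u$ do not meet $X^\circ_x$. So the module vanishes at every prime divisor outside the boundary.

At a boundary divisor attached to $x'$, it is killed by the ideal of $X_{x'}$, by Corollary 3.2.2. It is then also killed by $\psi_{x'}$, by (3.2.1). Together these generate the maximal ideal there, because $X^\circ_{x'}$ is smooth over $S$. So the length is at most one.

Pushing the cycle of $\mathcal N_x/\mathcal N_x^\circ$ forward to $\operatorname{Spec}A$, we obtain

$$\prod_{y\in\mathcal S}\textstyle\det_{x,y}=\text{unit}\cdot\displaystyle\prod_{x'}\psi_{x'}^{\,n(x')},\qquad n(x')\le\mathrm{rank}_A\,\mathcal O_{x'}=\sum_{y\in\mathcal S}\delta(x',y).$$

The last equality is the inductive hypothesis. Equality $n(x')=\mathrm{rank}_A\mathcal O_{x'}$ requires length one at every component of $\operatorname{Spec}\mathcal O_{x'}/\psi_{x'}$.

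Evaluating at the point $\kappa$ of Proposition 2.4.1 gives $\sum_{x'} n(x')\ge\sum_{x',y}\delta(x',y)$. So equality holds for every $x'$, and the length is one at every boundary divisor. Each component of $\operatorname{Spec}\mathcal O_x$ contains such a divisor, and so lies in the support. ∎

### 4.4. Proof of Theorem 1.3.1

We construct compatible isometries $u_{\le x}:\mathbf M_{\le x}\to\mathbf M'_{\le x}$ of $(\mathbf R,\mathcal E)$-bimodules. Suppose that $u_{<x}$ is given. It induces an isomorphism

$$\bar u:\mathcal N_x/\mathcal N_x^\circ\to\mathcal N'_x/\mathcal N_x'^\circ .$$

The forms on $\mathbf M$ and $\Delta_x$ give a bilinear form $\mathcal B:\mathcal N_x\times\mathcal N_x\to\operatorname{Frac}A$. The ring $\mathcal O_x$ is self-adjoint for it, and $\mathcal N^\circ_x$ is the dual lattice of $\mathcal N_x$. Define $\mathcal B'$ in the same way. Since $u_{<x}$ is an isometry, $\bar u$ carries $\mathcal B$ to $\mathcal B'$ modulo $A$.

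It suffices to lift $\bar u$ to an $\mathcal O_x$-linear isometry $u:\mathcal N_x\to\mathcal N'_x$. Indeed, (4.3.1) then gives $u_{\le x}$. It is an isometry because $\mathcal E/J_{>x}$ embeds in $\mathcal E/J_{\ge x}\times\mathrm{End}(\nabla_x)$.

Let $\mathcal K$ be the total ring of fractions of $\mathcal O_x$. Write $\mathcal B=\mathrm{Tr}_{\mathcal K/\operatorname{Frac}A}\circ q$, where $q$ is $\mathcal K$-bilinear, and similarly for $\mathcal B'$. Let $\mathfrak c\subset\mathcal K$ be the trace dual of $\mathcal O_x$.

The modules $\mathcal N_x$ and $\mathcal N_x'$ are Cohen–Macaulay, and $\mathcal O_x$ is regular in codimension one. So they are reflexive modules of rank one over the normalization. We may therefore work over one component $\operatorname{Spec}\widetilde{\mathcal O}$ of the normalization.

The generic isometries from $q$ to $q'$ form a torsor under $\pm1$. Let $Z\to\operatorname{Spec}\widetilde{\mathcal O}$ be the normalization in this torsor. At a regular point of $\operatorname{Spec}\mathcal O_x$, choose generators $n$ of $\mathcal N_x$ and $n'$ of $\mathcal N'_x$. By Proposition 4.3.1, both $q(n,n)$ and $q'(n',n')$ generate the sheaf of sections of $\mathfrak c$ with simple poles along the boundary. Their ratio is therefore a unit. Near this point $Z$ is the étale cover

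$$\gamma^2=q(n,n)/q'(n',n'),$$

and the tautological isometry $n\mapsto\gamma n'$ identifies the two modules.

Near the same point, $\bar u(n)=\bar\gamma n'$, where $\bar\gamma$ is a unit on the reduced boundary divisor. The form $\mathcal B$ modulo $A$ determines $q$ modulo $\mathfrak c$. So $\bar\gamma$ satisfies the same equation as $\gamma$. Thus $\bar u$ defines a section of $Z$ over the part of the boundary which lies in the regular locus. It remains to extend this to a section of $Z$.

If $x=z$, then $Z$ is étale over a strictly henselian ring, and there is no boundary. So assume $x\ne z$.

Each irreducible component of $\{\mathfrak f=0\}\subset Z$ lies generically in the given section or in its negative. Two components of opposite kinds cannot meet at a point of codimension two of $Z$. Such a point lies over a regular point, by Proposition 3.3.1, and there the two sections are disjoint.

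On the other hand, a hypersurface in the spectrum of a complete local domain is connected in codimension one [SGA2, XIII 2.1]. Both kinds of component occur, so $Z$ is not irreducible. It therefore consists of two copies of $\operatorname{Spec}\widetilde{\mathcal O}$. By the same connectedness, the given section over $\{\mathfrak f=0\}$ lies in a single copy. Every other boundary divisor meets $\{\mathfrak f=0\}$ at a regular point, so the section over it lies in the same copy.

This copy defines a generic isometry $u$. It identifies $\mathcal N_x$ with $\mathcal N'_x$ in codimension one, and hence everywhere. It induces $\bar u$ at the generic points of the boundary. The module $\mathcal N'_x/\mathcal N_x'^\circ$ is Cohen–Macaulay, so $u$ induces $\bar u$.

We conclude that $\mathbf M\cong\mathbf M'$. Modulo $\mathfrak a^N$ and $\mathfrak m_\Lambda^N$, this isomorphism is a finite invertible matrix which intertwines finitely many generators of $\mathbf R$. By Łoś's theorem, it comes from an isomorphism for almost every term of the sequence. We reduce modulo $\mathfrak m^N$ and set the added variables to zero. So no sequence of counterexamples to Theorem 1.3.1 exists. ∎

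## 5. Global applications

In this section we check the axioms for definite unitary groups and deduce Theorems 1.1.1 and 1.2.1.

### 5.1. Setup

Let $F/F^+$ be a CM extension which is unramified at all finite places, with $F^+\ne\mathbb Q$. Assume that $p>2n+2$ is unramified in $F$, and that the places above $p$ split in $F$. Let $\mathbb G/F^+$ be a definite unitary group of rank $n$ which splits over $F$ and is quasi-split at all finite places. We take hyperspecial level outside $p$.

Fix a nonempty set of places above $p$, defining $\mathcal O_p$, $K$ and $\bar\rho$. At any remaining places above $p$ we take hyperspecial level and a fixed weight in the Fontaine–Laffaille range. We assume that:

- $\bar r$ is automorphic of this level, and $\bar r(G_{F(\zeta_p)})$ is adequate;
- the extremal weights of $\bar\rho$, in the sense of [LLLM3], are modular for $\bar r$ at this level.

The arithmetic stabilizers have order prime to $p$, because $[F(\zeta_p):F]>n$. So no auxiliary place is needed.

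**Proposition 5.1.1.** *For sufficiently generic $\bar\rho$, the functor $M$ constructed in [CEG+] is a self-dual minimal patching functor.*

*Proof.* Axioms (1) and (2) are proved as in [CEG+, Lemma 4.18]. Axiom (4) is the weight elimination theorem of [LLL]. A type as in axiom (5) contains an extremal weight, by the definition of such weights.

For axiom (3), diagonalize the hermitian form. Complex conjugation of matrices is then an automorphism $c$ of $\mathbb G$. At split places it is conjugate to $g\mapsto{}^tg^{-1}$. At inert places it preserves each conjugacy class of hyperspecial subgroups. We can therefore choose $\gamma\in\mathbb G(\mathbb A^\infty_{F^+})$ such that $\vartheta=\mathrm{Ad}(\gamma)\circ c$ has the following properties:

- it preserves the level at inert places;
- at a Taylor–Wiles place, it is $g\mapsto\epsilon\,{}^tg^{-1}\epsilon^{-1}$, where $\epsilon$ is block scalar with entries $1$ and a uniformizer;
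- at every other split place, it is $g\mapsto{}^tg^{-1}$.

The second condition ensures that $\vartheta$ preserves the level subgroups of [Th].

Summing $\langle\phi(g),\phi'(c(g)\gamma^{-1})\rangle$ over the double coset space, with the usual weights, gives a perfect pairing between forms with coefficients in $V$ and in $V^*$. The adjoint of the double coset of $g$ is the double coset of $\vartheta(g)^{-1}$. All Hecke and diamond operators used in patching are represented by diagonal matrices, so they are self-adjoint.

The pairing therefore stays perfect after localization. It is natural in $V$, and it patches (compare [IKM, §11]). We obtain an $R_\infty$-linear natural isomorphism

$$M(V^*)\cong\mathrm{Hom}_{S_\infty}(M(V),S_\infty[1/p]/S_\infty),$$

where $S_\infty$ is the usual ring of diamond and framing variables. Grothendieck duality turns this into axiom (3). ∎

The patching variables form a regular sequence on every $M(V)$, and each $M(L)[1/p]$ is locally free. So the axioms are preserved under any local specialization of $\mathcal O[\![y_1,\dots,y_h]\!]$ to $\mathcal O$ or to $\mathcal O[\![y]\!]$. This removes the dependence of $m$ on $h$.

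### 5.2. Proof of Theorem 1.1.1

The dual of $\pi(\bar r)[\mathfrak m_{K_1}^N]$ is $M(\mathbb F[\![K]\!]/\mathfrak a^N)/\mathfrak m$, with $K$ acting by functoriality. Set the patching variables to zero, and apply Theorem 1.3.1 with $h=0$. ∎

### 5.3. Proof of Theorem 1.2.1

Let $\mathcal O'$ be the ring of integers of $E\cdot\mathcal O[1/p]$. The lift $r$ defines a point $\xi:R_\infty\to\mathcal O'$. Each $\xi(y_i)$ is a power series in a fixed uniformizer of $\mathcal O'$. After specializing, we may thus assume that $h=1$ and that $\xi$ depends only on $\rho$.

The representation $\sigma(\lambda,\tau)$ has a constituent in $W^?(\bar\rho^{\rm ss})$. So $\tau=\tau_{x,\lambda}$ with $x$ bounded. Let $L_0$ be as in Lemma 2.3.1, extended to $\mathcal O'$. By that lemma and Proposition 4.2.1(3), there is a bounded $c$ with two properties:

- every lattice is homothetic to a lattice $L$ with $p^cL_0\subset L\subset L_0$;
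- the fiber of $M(L_0)$ at $\xi$ is $\mathcal O'\oplus\mathcal T$, with $p^c\mathcal T=0$.

Let $\gamma(L)$ generate the image of $M(L)$ in the free quotient $\mathcal O'$. The $K$-maps from $L$ to the integral eigenspace of $r$ form the $\mathcal O'$-dual of the fiber of $M(L)$ at $\xi$. So, as in [EGS, §8], the lattice induced by cohomology is homothetic to $\sum_L\gamma(L)^{-1}L$.

Put $N=2c+1$. Consider the image of $M(L/p^NL_0)$ in the fiber of $M(L_0/p^NL_0)$ at $\xi$. Multiplying it by $p^c$ gives $p^c\gamma(L)\mathcal O'/p^N$, which determines the valuation of $\gamma(L)$. The module $L_0/p^NL_0$ is killed by $\mathfrak a^N$, and this fiber is killed by $\mathfrak m^{eN}$. By Theorem 1.3.1, the valuations of the $\gamma(L)$ depend only on $\rho$. ∎
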